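\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage[parfill]{parskip}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmsharp}{Theorem \ref{thm:sharp}}
\newtheorem*{thmhomology}{Theorem \ref{thm:homology}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lC}{\ell_{\mathcal{C}}}
\newcommand{\LC}{L_{\mathcal{C}}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[Cycles in veering triangulations]{Cycles in veering triangulations: their lengths and the shortest translations of the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}


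\begin{abstract}
The directed cycles associated to the veering triangulation of a pseudo-Anosov mapping torus determine a numerical semigroup. We show that this semigroup controls the asymptotic translation length of the monodromy on the curve graph, and draw two consequences: (1) the least translation length on the closed surface of genus $g$ is $1/(g^2+O(g))$; and (2) among maps that fix a $k$-dimensional subspace of homology, it is comparable to $(k+1)/g^2$, as conjectured by Baik, Kim, and Wu.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Masur and Minsky showed in \cite{MM99} that a pseudo-Anosov homeomorphism $f$ of a surface $S$ has positive \textit{asymptotic translation length}
$$\lC(f)=\lim_{j \to \infty} \frac{d_{\mathcal{C}}(\gamma,f^j(\gamma))}{j}$$
on the curve graph $\mathcal{C}(S)$. The infimum $\LC(S)$ of these lengths is the counterpart, for the curve graph, of the minimal dilatation. For the closed surface $S_g$, Gadre and Tsai (\cite{GT11}) proved that $\LC(S_g)$ has order $1/g^2$, with upper and lower constants that differ by a factor of more than a hundred. Kin and Shin (\cite{KS19}) later lowered the upper bound to
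\begin{equation} \label{eq:KS}
\LC(S_g) \leq \frac{1}{g^2-2g-1} \qquad \text{for } g \geq 3.
\end{equation}
This leaves the problem of whether $g^2 \LC(S_g)$ converges, and to what value. The corresponding question for dilatations is due to McMullen (\cite{McM00}); see \cite{TZ24} for its solution on punctured spheres.

A second line of work concerns the influence of homology. Write $\kappa(f)$ for the dimension of the subspace of $H_1(S;\R)$ fixed pointwise by $f$, and $\LC(k,g)$ for the infimum of $\lC(f)$ over the pseudo-Anosov maps of $S_g$ with $\kappa(f) \geq k$. Baik and Shin (\cite{BS20}) showed that $\LC(2g,g)$, the infimum over the Torelli group, has order $1/g$. Motivated by the theorem of Agol, Leininger, and Margalit on dilatations (\cite{ALM16}), Baik, Kim, and Wu (\cite{BKW}) proved that
$$\frac{C_1}{g(2g-k+1)} \leq \LC(k,g) \leq C_2 \frac{k+1}{g \log g}.$$
They found examples of order $(k+1)/g^2$ along a sequence of pairs $(k,g)$, and conjectured that this is the true order throughout.

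In this paper we solve both problems. First, the examples of Kin and Shin are asymptotically optimal.

\begin{thmsharp}
There is a universal constant $C$ such that every pseudo-Anosov homeomorphism $f:S \to S$ satisfies
$$\frac{1}{\lC(f)} \leq \frac{\chi(S)^2}{4}+C|\chi(S)|.$$
Consequently $1/\LC(S_g)=g^2+O(g)$, and $\lim_{g \to \infty} g^2 \LC(S_g)=1$.
\end{thmsharp}

Second, the conjecture of Baik, Kim, and Wu holds.

\begin{thmhomology}
Every pseudo-Anosov homeomorphism $f:S \to S$ satisfies
$$\lC(f) \geq \frac{\kappa(f)+1}{24000\, \chi(S)^2}.$$
Conversely, there is a universal constant $C$ such that $\LC(k,g) \leq C(k+1)/g^2$ for all $g \geq 2$ and $0 \leq k \leq 2g$.
\end{thmhomology}

The lower bound in Theorem \ref{thm:homology} uses a graph from the work of Agol and Tsang on flow graphs (\cite{AT24}). They cut the flow graph of a layered veering triangulation open along a fiber, obtaining a directed graph $G$ with $O(|\chi(S)|)$ vertices, however large the triangulation is. They then divide $G$ into strongly connected components, and trace any failure of strong connectivity back to a rigid structure in the 3-manifold. We consider a quantitative failure of connectivity. If $\lC(f)$ is small, then paths of a prescribed large length fail to connect all pairs of vertices. This forces $G$ to break into components of large period once a few vertices are removed, which bounds $\kappa(f)$. In the extreme case it forces the mapping torus, with boundedly many orbits drilled out, to have a wide 2-dimensional cone of fibrations. The constant $\frac14$ comes from the integrality of the Thurston norm on that cone.

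The closest earlier use of veering triangulations is due to Strenner (\cite{Str23}). He used a theorem of Minsky and Taylor (\cite{MT17}) to compute the asymptotics of translation lengths on the arc graph, as the fibration varies in a fixed fibered cone. Section \ref{sec:semigroup} uses that theorem in the same way, but with estimates that do not depend on the 3-manifold. The link between the mixing time of a directed graph and the Frobenius problem for its cycle lengths is classical, see \cite{DM64}.

The paper is arranged as follows. Section \ref{sec:background} collects the facts we need about veering triangulations and fibered cones. In Section \ref{sec:semigroup}, we define the cycle semigroup and bound $\lC(f)$ in terms of it. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp} and Theorem \ref{thm:homology} in Section \ref{sec:homology}; neither of these sections relies on the other. Section \ref{sec:questions} contains an application to punctured surfaces and some questions.

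{\bf Notational conventions.}
\begin{itemize}
    \item $S=S_{g,n}$ is an oriented surface of genus $g$ with $n$ punctures, where $3g-3+n \geq 2$, and $\overline{S}$ is $S$ with the punctures filled in. Homeomorphisms preserve orientation.
    \item Paths in directed graphs are directed. A \textit{cycle} is a nonconstant closed path, not necessarily simple.
    \item Semigroups contain $0$.
\end{itemize}

\section{Background: veering triangulations and fibered cones} \label{sec:background}

Fix a pseudo-Anosov homeomorphism $f:S \to S$. Give $\overline{S}$ the associated singular flat structure, with $f$ stretching the vertical direction. Let $Z \subset \overline{S}$ consist of the singularities and the punctures, let $S^\circ=\overline{S} \setminus Z$, and let $M^\circ$ be the mapping torus of $f$ on $S^\circ$. We set
$$N=2|\chi(S^\circ)|,$$
so that an ideal triangulation of $S^\circ$ has $N$ triangles and $3N/2$ edges. By the Poincar\'e--Hopf formula, $S$ contains at most $2|\chi(S)|$ singularities. Hence
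\begin{equation} \label{eq:N}
2|\chi(S)| \leq N \leq 6|\chi(S)|.
\end{equation}

We use Gu\'eritaud's description (\cite{Gue16}) of Agol's veering triangulation (\cite{Ago11}).

\begin{defn}
A \textit{rectangle} is a Euclidean rectangle with horizontal and vertical sides in the completed universal cover of $S^\circ$, with no completion point in its interior. A maximal rectangle has exactly one completion point in the interior of each side. These four points span a \textit{tetrahedron}, whose edges are saddle connections. The edge from the left side to the right side is the \textit{wide edge}, and the edge from the bottom side to the top side is the \textit{tall edge}.
\end{defn}

\begin{prop}[{\cite{Ago11}, \cite{Gue16}}] \label{prop:veering}
These tetrahedra descend to an ideal triangulation $\widehat{\Delta}$ of $S^\circ \times \R$ and to a finite ideal triangulation $\Delta$ of $M^\circ$, with the following properties.
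\begin{enumerate}
    \item The tetrahedra of $\widehat{\Delta}$ can be listed as $(t_i)_{i \in \Z}$, with $t_i$ lying between ideal triangulations $\delta_i$ and $\delta_{i+1}$ of $S^\circ$. One passes from $\delta_i$ to $\delta_{i+1}$ by replacing the wide edge of $t_i$ with its tall edge. For some $K \geq 1$ and all $i$, we have $f(t_i)=t_{i+K}$ and $f(\delta_i)=\delta_{i+K}$.
    \item Each edge $a$ of $\widehat{\Delta}$ is the tall edge of exactly one tetrahedron $t^-(a)$ and the wide edge of exactly one tetrahedron $t^+(a)$.
    \item In the universal cover, each face spans a rectangle. Extending this rectangle horizontally gives the earlier of the two adjacent tetrahedra, and extending it vertically gives the later one.
\end{enumerate}
\end{prop}

\begin{defn}
The \textit{dual graph} $\Gamma$ has a vertex for each tetrahedron of $\Delta$ and an edge for each face, directed from the earlier tetrahedron to the later one. We write $\widehat{\Gamma}$ for its lift to $\widehat{\Delta}$. Going around an edge $a$ in either direction gives two paths in $\widehat{\Gamma}$ from $t^-(a)$ to $t^+(a)$, which we call the \textit{sides} of $a$.
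\end{defn}

The graph $\Gamma$ is the 1-skeleton of the 2-complex dual to $\Delta$, which is a deformation retract of $M^\circ$. The 2-cell dual to $a$ is bounded by the two sides of $a$.

Recall that the \textit{arc graph} of $S^\circ$ has a vertex for each isotopy class of essential arcs between punctures, and an edge for each pair of classes with disjoint representatives. Two edges of $\widehat{\Delta}$ are adjacent in it exactly when they do not cross in $S^\circ$.

\begin{thm}[{\cite{MT17}}] \label{thm:MT}
Any two edges of $\widehat{\Delta}$ are joined by a geodesic in the arc graph of $S^\circ$ whose vertices are all edges of $\widehat{\Delta}$.
\end{thm}

We finish with fibered cones. When we speak of the suspension flow on a mapping torus, the punctures are understood to be blown up to circles. The prongs at a puncture then suspend to closed orbits on a boundary torus.

\begin{thm}[{\cite{Thu86}, \cite{Fri79}, \cite{Fri82}}] \label{thm:TF}
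Let $M$ be the mapping torus of a pseudo-Anosov homeomorphism. The Thurston norm $x$ is a norm on $H^1(M;\R)$ taking integer values on integral classes. The integral classes dual to fibrations are those in the open cones over certain top-dimensional faces of its unit ball, called \emph{fibered cones}. The fiber dual to such a class $u$ has Euler characteristic $-x(u)$.

The closure of the fibered cone containing the given fibration consists of the classes that are nonnegative on all closed orbits of the suspension flow. Every fiber in this cone is a cross section of that flow. Its return map is pseudo-Anosov, with foliations cut out by the suspended foliations.
\end{thm}

\begin{thm}[{\cite[Section 5]{LMT24}}] \label{thm:LMT}
A class in $H^1(M^\circ;\R)$ lies in the closure of the fibered cone of $f$ if and only if it is nonnegative on every cycle of $\Gamma$.
\end{thm}

\section{The cycle semigroup} \label{sec:semigroup}

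\subsection{Weights of cycles}

Define the \textit{level} of a tetrahedron of $\widehat{\Delta}$ by $\lev(t_i)=\lfloor i/K \rfloor$, so that $f$ raises levels by $1$. The \textit{weight} $\phi(w)$ of a path $w$ in $\Gamma$ is the change in level along any of its lifts. Thus $\phi$ is a nonnegative cocycle, positive on cycles, which represents the class of the fibration.

The weight of an edge of $\Gamma$ is the number of triangles of $\delta_0$ that project to the dual face. Hence the weights of all the edges of $\Gamma$ add up to $N$. The two sides of an edge $a$ have the same weight, and together they cross each face of $\Delta$ at most three times. In particular,
\begin{equation} \label{eq:side}
\text{each side of an edge has weight at most } 2N.
\end{equation}

\begin{defn}
The \textit{cycle semigroup} $\Sigma \subset \Z_{\geq 0}$ of $f$ is generated by the weights of the cycles of $\Gamma$. Its \textit{conductor} $c$ is the least nonnegative integer such that $\Sigma$ contains every integer $\geq c$.
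\end{defn}

The graph $\Gamma$ is connected, and each vertex has two incoming and two outgoing edges. So $\Gamma$ has an Euler circuit, and in particular is strongly connected. It follows that its cycles generate $H_1(\Gamma)$, and hence $H_1(M^\circ)$. Since $\phi$ is primitive, $\gcd \Sigma=1$ and $c$ is finite. Decomposing cycles into simple cycles, we see that $\Sigma$ is generated by integers that are at most $N$.

We will use the following elementary fact several times.

\begin{lemma} \label{lemma:coins}
Let $\Sigma'$ be a semigroup generated by positive integers that are at most $B$, and let $p=\gcd \Sigma'$.
\begin{enumerate}
    \item Every residue class modulo $m$ that meets $\Sigma'$ contains an element of $\Sigma'$ that is at most $mB$.
    \item If $m \in \Sigma'$ is nonzero, then $\Sigma'$ contains every multiple of $p$ that is at least $mB$.
\end{enumerate}
In particular, $c \leq mN$ for every nonzero $m \in \Sigma$, and $c \leq N^2$.
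\end{lemma}
\begin{proof}
A sum of $m$ or more generators has a nonempty subsum divisible by $m$, which can be removed. This gives (1). For (2), note that $\Sigma'$ meets the class modulo $m$ of every multiple of $p$. Apply (1) and add a multiple of $m$.
\end{proof}

\subsection{From paths to crossings}

The Euler circuit is what makes the next estimate independent of the number of tetrahedra.

\begin{lemma} \label{lemma:path}
If $\lev(t')-\lev(t) \geq c+2N$, then there is a path from $t$ to $t'$ in $\widehat{\Gamma}$.
\end{lemma}
\begin{proof}
Starting from the image of $t$ in $\Gamma$, go once around an Euler circuit, then continue along it to the image of $t'$. This path $w$ has weight at most $2N$, so $\lev(t')-\lev(t)-\phi(w)$ is a sum of weights of cycles. Since $w$ visits every vertex, we can splice all of these cycles into it. The lift of the resulting path that starts at $t$ ends at a tetrahedron in the $f$-orbit of $t'$ with the same level as $t'$. That tetrahedron is $t'$.
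\end{proof}

\begin{lemma} \label{lemma:cross}
If there is a path from $t$ to $t'$ in $\widehat{\Gamma}$, then the wide edge of $t$ crosses the tall edge of $t'$ in $S^\circ$.
\end{lemma}
\begin{proof}
For maximal rectangles, write $R \preceq R'$ if $R \cap R'$ contains a rectangle with the height of $R$ and the width of $R'$. This relation is transitive: if $R \preceq R' \preceq R''$, the two given rectangles are a horizontal and a vertical strip of $R'$, and their intersection shows that $R \preceq R''$.

Lift the path to the universal cover, and let $R$ and $R'$ be the maximal rectangles at its two ends. By Proposition \ref{prop:veering}(3) and transitivity, $R \preceq R'$. Let $Q \subset R \cap R'$ be as in the definition. The wide edge of $R$ passes through $Q$ from left to right, missing its top and bottom. The tall edge of $R'$ passes through $Q$ from bottom to top, missing its left and right. So they cross in the interior of $Q$.
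\end{proof}

\begin{thm} \label{thm:conductor}
Every pseudo-Anosov homeomorphism satisfies $1/\lC(f) \leq c+4N$.
\end{thm}
\begin{proof}
For an edge $a$ of $\widehat{\Delta}$, set $\lev(a)=\lev(t^-(a))$. If $\lev(a')-\lev(a) \geq c+4N$, then $\lev(t^-(a'))-\lev(t^+(a)) \geq c+2N$ by \eqref{eq:side}, so $a$ and $a'$ cross by Lemmas \ref{lemma:path} and \ref{lemma:cross}. Hence the levels of two edges that are adjacent in the arc graph differ by less than $c+4N$. By Theorem \ref{thm:MT}, the distance from $a$ to $f^j(a)$ in the arc graph is at least $j/(c+4N)$. So the asymptotic translation length of $f$ on the arc graph of $S^\circ$ is at least $1/(c+4N)$.

Now every essential curve in $S$ has a flat geodesic representative, possibly passing through punctures, which is a concatenation of saddle connections. The saddle connections that occur for one simple curve, or for two disjoint ones, do not cross in $S^\circ$ (see \cite[Section 2]{MT17}). Fix a curve $\gamma$ and one of its saddle connections $\sigma$. Given an edge path from $\gamma$ to $f^j(\gamma)$ in $\mathcal{C}(S)$, choose a saddle connection from each intermediate curve. This gives an edge path from $\sigma$ to $f^j(\sigma)$ in the arc graph which is no longer than the given one. The theorem follows by letting $j \to \infty$.
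\end{proof}

Since $c \leq N^2$, this already recovers the order of the lower bound in \cite{GT11}. The next two sections improve the bound on $c$ in two different ways.

\section{The shortest translation length} \label{sec:sharp}

In this section we fix $\epsilon>0$ and analyze the maps for which $c \geq \epsilon N^2$. The constants $C_i$ depend only on $\epsilon$.

The first step is purely arithmetic: a semigroup with such a large conductor is the projection of a bounded configuration in the plane. The use of a covering radius in the proof follows Kannan (\cite{Kan92}). Write $\Sigma_0=\Sigma \cap [1,4N]$.

\begin{lemma} \label{lemma:ranktwo}
Suppose $c \geq \epsilon N^2$. Then there are a map $v:\Sigma_0 \to \Z^2$ and a surjective homomorphism $\pi:\Z^2 \to \Z$ such that
\begin{enumerate}
    \item $\pi(v(m))=m$ and $|v(m)| \leq C_1$ for all $m \in \Sigma_0$,
    \item $v(\Sigma_0)$ generates the group $\Z^2$, and
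    \item every nonzero vector in $\ker \pi$ has length at least $N/C_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
List the elements of $\Sigma_0$ as $m_1<\dots<m_r$. They generate $\Sigma$. Since $m_1 \leq N$, we have $r \geq 4$ and $m_r \geq 3N$. A theorem of Erd\H{o}s and Graham (\cite{EG72}) states that the semigroup generated by positive integers $m_1<\dots<m_r$ with greatest common divisor $1$ has conductor at most $2m_r^2/r$. Hence $r \leq 32/\epsilon$.

Let $\mathbf{m}=(m_1,\dots,m_r)$ and $\Lambda=\{y \in \Z^r: \mathbf{m} \cdot y=0\}$. This lattice has rank $r-1$ and covolume $|\mathbf{m}| \leq 4N\sqrt{r}$. Let $1 \leq \lambda_1 \leq \dots \leq \lambda_{r-1}$ be its successive minima. For $j \in \Z$, each point of the hyperplane $\mathbf{m} \cdot y=j$ is within $r\lambda_{r-1}$ of an integer point of that hyperplane. Apply this to the point whose coordinates all equal $j/\sum m_i$. If $j \geq 4r^2N\lambda_{r-1}$, the resulting integer point has nonnegative coordinates, so $j \in \Sigma$. Therefore $\epsilon N^2 \leq c \leq 5r^2N\lambda_{r-1}$, that is, $\lambda_{r-1} \geq \epsilon N/(5r^2)$.

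By Minkowski's second theorem, $\lambda_1 \cdots \lambda_{r-1}/|\mathbf{m}|$ is bounded in terms of $r$. It follows that $\lambda_{r-2}$ is bounded in terms of $\epsilon$. Take independent vectors of $\Lambda$ realizing $\lambda_1,\dots,\lambda_{r-2}$, and let $\Lambda_0 \subset \Lambda$ be the set of integer points in their span. For a given $\epsilon$ there are finitely many possibilities for $(r,\Lambda_0)$. For each one, fix an isomorphism $\Z^r/\Lambda_0 \cong \Z^2$ in advance.

Let $v(m_i)$ be the image of the $i$th basis vector, and let $\pi$ be induced by $\mathbf{m}$. Then (1) and (2) hold. Writing $\pi=(p,q)$, the kernel of $\pi$ is generated by $(-q,p)$, whose length is at least $\pi(v(m_r))/|v(m_r)| \geq N/C_1$.
\end{proof}

From now on we assume that $c \geq \epsilon N^2$ and $N>4C_1^2$. Set $v(0)=0$. By (1) and (3), for elements of $\Sigma_0 \cup \{0\}$ we have
\begin{equation} \label{eq:additive}
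m+m'=m''+m''' \quad \Longrightarrow \quad v(m)+v(m')=v(m'')+v(m''').
\end{equation}

Let $\cK \subset \R^2$ be the closed convex cone spanned by $v(\Sigma_0)$. Choose $\psi:\Z^2 \to \Z$ so that $(\pi,\psi)$ is an automorphism of $\Z^2$. Then $\cK=\{s\pi \leq \psi \leq s'\pi\}$ for some $s<s'$. We write $\omega=s'-s$.

\begin{lemma} \label{lemma:width}
We have $c \leq 1/\omega+C_2N$.
\end{lemma}
\begin{proof}
Let $\Sigma'$ be the semigroup generated by $v(\Sigma_0)$. Every lattice point of $\cK$ is the sum of an element of $\Sigma'$ and one of the finitely many lattice points in $\sum_m [0,1] \cdot v(m)$. Each of the latter is a difference of two elements of $\Sigma'$. Adding up the subtracted terms, we get $y_0 \in \Sigma'$ with $y_0+(\cK \cap \Z^2) \subset \Sigma'$. There are finitely many possibilities for the set $v(\Sigma_0)$, so we can take $y_0$ to be a sum of boundedly many generators. Then $\pi(y_0)$ is at most a bounded multiple of $N$.

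For every integer $j \geq 1/\omega$, the interval $[sj,s'j]$ contains an integer, so $\cK$ contains a lattice point $y$ with $\pi(y)=j$. Hence $j+\pi(y_0) \in \pi(\Sigma')=\Sigma$.
\end{proof}

Next we transfer this planar picture to the 3-manifold. For $z \in Z$, let $\mu_z \in H_1(M^\circ)$ be the class of a small loop around $z$ in the fiber.

\begin{prop} \label{prop:class}
There is a surjective homomorphism $\Psi:H_1(M^\circ) \to \Z^2$ such that
\begin{enumerate}
    \item $\pi \circ \Psi=\phi$,
    \item $\Psi$ sends every closed orbit of the suspension flow into $\cK$, and
    \item $\Psi(\mu_z)=0$ for all but at most $C_3$ points $z \in Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a base vertex of $\Gamma$. For each vertex $t$, choose a simple path $P_t$ from the base vertex to $t$, and a simple path $Q_t$ from $t$ back to it. These have weight at most $N$. For a path $w$ from $t$ to $t'$ of weight at most $2N$, define
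$$\Psi(w)=v(\phi(P_t w Q_{t'}))-v(\phi(P_{t'}Q_{t'})).$$
Both arguments of $v$ lie in $\Sigma_0 \cup \{0\}$. Notice that $|\Psi(w)| \leq 2C_1$, and that $\Psi(w)$ depends only on the endpoints and the weight of $w$.

If $w'$ goes from $t'$ to $t''$ and $\phi(ww') \leq 2N$, then
$$\phi(P_t w Q_{t'})+\phi(P_{t'} w' Q_{t''})=\phi(P_t ww' Q_{t''})+\phi(P_{t'}Q_{t'}),$$
and \eqref{eq:additive} gives $\Psi(ww')=\Psi(w)+\Psi(w')$. So the values of $\Psi$ on single edges form a cochain, whose sum along a path of weight at most $2N$ is given by the formula above. By \eqref{eq:side}, this applies to the two sides of any edge of $\Delta$. They have the same endpoints and the same weight, so $\Psi$ is a cocycle on the dual 2-complex. It thus defines a homomorphism on $H_1(M^\circ)$.

If $w$ is a simple cycle, then $\Psi(w)=v(\phi(w))$ by \eqref{eq:additive}. Simple cycles generate $H_1(M^\circ)$, so (1) holds. Each $m \in \Sigma_0$ is a sum of weights of simple cycles, so repeated use of \eqref{eq:additive} shows that $v(m)$ is in the image of $\Psi$. Hence $\Psi$ is surjective. Moreover, the classes
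$$u_1=(\psi-s\pi) \circ \Psi \qquad \text{and} \qquad u_2=(s'\pi-\psi) \circ \Psi$$
are nonnegative on all cycles of $\Gamma$. By Theorems \ref{thm:LMT} and \ref{thm:TF} they are nonnegative on all closed orbits, which is (2).

For (3), let $\deg(z)$ be the number of ends of edges of $\delta_0$ at $z$, so that $\sum_z \deg(z)=3N$. The class $\mu_z$ is represented by a loop with $\deg(z)$ edges in the graph dual to $\delta_0$. Each vertex of this loop lies on an edge of $\widehat{\Gamma}$; slide it back to the initial vertex of that edge. Each edge of the loop cuts across the 2-cell dual to some edge $a$; push it into the boundary of that cell, so that it passes through $t^-(a)$. The loop now consists of $2\deg(z)$ initial segments of sides, traversed forwards or backwards. Hence $|\Psi(\mu_z)| \leq 4C_1 \deg(z)$.

On the other hand, $\pi(\Psi(\mu_z))=\phi(\mu_z)=0$. If $\Psi(\mu_z) \neq 0$, Lemma \ref{lemma:ranktwo}(3) gives $\deg(z) \geq N/(4C_1^2)$. This can happen for at most $C_3=12C_1^2$ points.
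\end{proof}

Part (3) lets us fill almost all of the singular orbits back in. Without it, we would only get a bound in terms of $\chi(S^\circ)$, and lose a factor of up to $9$.

Let $S'$ be obtained from $S$ by removing the singularities $z$ with $\Psi(\mu_z) \neq 0$. This set is $f$-invariant because $\mu_{f(z)}=\mu_z$, and
\begin{equation} \label{eq:Sprime}
|\chi(S')| \leq |\chi(S)|+C_3.
\end{equation}
Let $M'$ be the mapping torus of $f$ on $S'$, and let $x$ be its Thurston norm. Then $\Psi$ descends to a surjection $H_1(M') \to \Z^2$. Let $V \subset H^1(M';\Z)$ be the rank two lattice with basis $\phi$ and $\psi \circ \Psi$.

A closed orbit in $M'$ either lies in $M^\circ$ or has a multiple homotopic to a boundary orbit of $M^\circ$. So $u_1$ and $u_2$ lie in the closure of the fibered cone of $M'$ that contains $\phi$. Since $u_1+u_2=\omega\phi$, all positive combinations of $u_1$ and $u_2$ lie in the open cone, and
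\begin{equation} \label{eq:sum}
x(u_1)+x(u_2)=\omega|\chi(S')|.
\end{equation}

\begin{lemma} \label{lemma:area}
We have $\omega \leq x(u_1)x(u_2)$.
\end{lemma}
\begin{proof}
Normalize area on $V \otimes \R$ so that $V$ has covolume $1$. The triangle $T$ with vertices $0$, $u_1/x(u_1)$, and $u_2/x(u_2)$ has area $\omega/(2x(u_1)x(u_2))$. We have to show that this is at most $\frac12$.

On the cone over $T$, the norm $x$ agrees with a linear functional, which is integral on $V$ because the lattice points of this cone generate $V$. Let $m\Z$ be the image of $V$ under the functional, with $m \geq 1$. Let $e \in V$ generate its kernel. The side of $mT$ opposite to $0$ lies on the first line of lattice points parallel to $e$. Write the difference of its endpoints as $\lambda e$ with $\lambda>0$. Then $mT$ has area $\lambda/2$, so $T$ has area $\lambda/(2m^2)$.

Suppose $m \geq 2$. The two endpoints have norm $m$, and $x(e) \geq 1$, so $\lambda \leq 2m$ by the triangle inequality. Hence $T$ has area at most $1/m \leq \frac12$.

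Suppose $m=1$. If $\lambda>1$, the interior of the side contains a lattice point. This is a fibered class of norm $1$. Its fiber has Euler characteristic $-1$ and carries a pseudo-Anosov map, so it is a once-punctured torus. But then $b_1(M')=1$, which is impossible since $V$ has rank two. Hence $\lambda \leq 1$, and again $T$ has area at most $\frac12$.
\end{proof}

Combining Lemma \ref{lemma:area} with \eqref{eq:sum} gives $\omega \leq \omega^2\chi(S')^2/4$. Then by Lemma \ref{lemma:width} and \eqref{eq:Sprime},
\begin{equation} \label{eq:final}
c \leq \frac{(|\chi(S)|+C_3)^2}{4}+C_2N.
\end{equation}
This is the last ingredient of our first main result.

\begin{thm} \label{thm:sharp}
There is a universal constant $C$ such that every pseudo-Anosov homeomorphism $f:S \to S$ satisfies
$$\frac{1}{\lC(f)} \leq \frac{\chi(S)^2}{4}+C|\chi(S)|.$$
Consequently $1/\LC(S_g)=g^2+O(g)$, and $\lim_{g \to \infty} g^2 \LC(S_g)=1$.
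\end{thm}
\begin{proof}
Take $\epsilon=1/144$. If $c<\epsilon N^2$, then $c \leq \chi(S)^2/4$ by \eqref{eq:N}. If $N \leq 4C_1^2$, then $c \leq N^2$ is bounded. In the remaining case \eqref{eq:final} holds. So the inequality follows from Theorem \ref{thm:conductor} and \eqref{eq:N}. For $S=S_g$ we have $\chi(S)^2/4=(g-1)^2$, and the matching bound is \eqref{eq:KS}.
\end{proof}

\section{Invariant homology} \label{sec:homology}

This section is devoted to the following result.

\begin{thm} \label{thm:homology}
Every pseudo-Anosov homeomorphism $f:S \to S$ satisfies
$$\lC(f) \geq \frac{\kappa(f)+1}{24000\, \chi(S)^2}.$$
Conversely, there is a universal constant $C$ such that $\LC(k,g) \leq C(k+1)/g^2$ for all $g \geq 2$ and $0 \leq k \leq 2g$.
\end{thm}

For the lower bound, we show that $\kappa(f)$ is at most the size of any set of vertices meeting all cycles of the graph $G$ of \cite{AT24}, and that a large conductor produces a small such set. For the upper bound, we build necklaces with many small beads and a few large ones.

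\subsection{The flow graph}

Let $a$ be an edge of $\widehat{\Delta}$. List the four vertices of the maximal rectangle of $t^-(a)$ from bottom to top, and let $b_1,b_2,b_3$ be the edges joining consecutive vertices. Then
\begin{equation} \label{eq:relation}
a=\pm b_1 \pm b_2 \pm b_3 \quad \text{in } H_1(\overline{S},Z).
\end{equation}

\begin{defn}[{\cite{LMT24}, \cite[Section 4]{AT24}}]
The \textit{flow graph} of $\widehat{\Delta}$ has the edges of $\widehat{\Delta}$ as its vertices, and an edge from each of $b_1,b_2,b_3$ to $a$ as above. The \textit{cut open flow graph} is the part that uses only the edges of $\delta_0,\dots,\delta_K$ and the tetrahedra $t_0,\dots,t_{K-1}$.

The graph $G$ has the $3N/2$ edges of $\delta_0$ as its vertices. It has an edge from $b$ to $a$ for each path, possibly constant, from $b$ to $f(a)$ in the cut open flow graph.
\end{defn}

This agrees with the graph in \cite{AT24} up to replacing $f$ with $f^{-1}$.

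\begin{lemma} \label{lemma:G}
\leavevmode
\begin{enumerate}
    \item The length of every cycle of $G$ lies in $\Sigma$.
    \item If a set $X$ of vertices meets every cycle of $G$, then $\kappa(f) \leq |X|$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the flow graph has an edge from $b$ to $a$, then $t^-(a)$ lies on a side of $b$, so $\widehat{\Gamma}$ has a path from $t^-(b)$ to $t^-(a)$. A cycle of length $j$ through $b$ in $G$ gives a path from $b$ to $f^j(b)$ in the flow graph, and hence a path from $t^-(b)$ to $f^j(t^-(b))$ in $\widehat{\Gamma}$. This projects to a cycle of weight $j$ in $\Gamma$, proving (1).

For (2), let $W$ be the cokernel of $f_*-1$ on $H_1(\overline{S},Z;\R)$. The space $H_1(\overline{S},Z;\R)$ is equivariantly dual to $H_1(S^\circ;\R)$, which surjects onto $H_1(S;\R)$. So $\kappa(f) \leq \dim W$.

The edges of $\delta_0$ span $W$. Iterating \eqref{eq:relation} expresses $f(a)$ as a signed sum of edges of $\delta_0$, with one term $\pm b$ for each edge of $G$ from $b$ to $a$. Thus in $W$, each vertex of $G$ is a linear combination of its predecessors. Since $G \setminus X$ has no cycles, its vertices can be ordered so that all of its edges point forward. By induction along this order, every vertex lies in the span of $X$.
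\end{proof}

\subsection{Cutting into small components}

Agol and Tsang showed that all strongly connected components of $G$ but one are single cycles, coming from walls (\cite[Sections 3 and 4]{AT24}). To make use of Lemma \ref{lemma:G}, we have to break up the remaining component as well. We do this by deleting spheres, a crude form of a standard method in graph theory (compare \cite{Sey95}).

\begin{lemma} \label{lemma:cut}
Let $H$ be a directed graph with $m$ vertices, and let $D \geq 1$ be an integer. One can delete at most $(m/D)^2$ vertices so that every strongly connected component of what remains has directed diameter less than $3D$.
\end{lemma}
\begin{proof}
We maintain a partition of the remaining vertices into blocks, such that each strongly connected component lies in one block. At the start there is a single block.

Suppose a component $J$ contains a vertex at distance at least $3D$ from a vertex $o$, with distances measured along paths in $J$. For some $j$ with $D \leq j<2D$, at most $m/D$ vertices of $J$ are at distance exactly $j$ from $o$. Delete them. Then split the block containing $J$ into the set of vertices of $J$ at distance less than $j$ from $o$, and the rest. No edge leads from the first part to what remains of $J$ in the second, so each new component lies in one block. Both parts have at least $D$ vertices.

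After the first step, every block has at least $D$ vertices. So the process stops after at most $m/D$ steps, each of which deletes at most $m/D$ vertices.
\end{proof}

\begin{lemma} \label{lemma:period}
Let $J$ be a strongly connected subgraph of $G$ that contains a cycle and has diameter less than $3D$. Then for some integer $p \geq 1$ with $c \leq 36D^2+pN$, there is a set of at most $|J|/p$ vertices meeting every cycle of $J$.
\end{lemma}
\begin{proof}
Let $p$ be the greatest common divisor of the lengths of the cycles of $J$ of length at most $6D$. Fix a vertex $o$, and let $d(a)$ be the distance from $o$ to $a$ in $J$. Given an edge from $b$ to $a$, we have paths from $o$ to $a$ of lengths $d(b)+1$ and $d(a)$. Closing both up by a shortest path from $a$ to $o$ shows that $d(b)+1 \equiv d(a) \pmod p$. So $d$ takes every value modulo $p$ along each cycle of $J$, and the least populous residue class is the required set.

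By Lemmas \ref{lemma:G}(1) and \ref{lemma:coins}(2), $\Sigma$ contains every multiple of $p$ that is at least $36D^2$. By Lemma \ref{lemma:coins}(1), it also contains an element of size at most $pN$ in each residue class modulo $p$. Hence $c \leq 36D^2+pN$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:homology}]
Write $\kappa=\kappa(f)$. By Lemma \ref{lemma:G}(2), $\kappa \leq 3N/2$. We claim that $\kappa c \leq 651N^2$. This is clear if $c<72$. Otherwise let $D=\lfloor \sqrt{c/72} \rfloor$, so that $c/288 \leq D^2 \leq c/72$.

Apply Lemma \ref{lemma:cut} to $G$, and then Lemma \ref{lemma:period} to each resulting component that contains a cycle. Each time, $p \geq c/(2N)$. We obtain a set $X$ meeting every cycle of $G$ with
$$|X| \leq \left( \frac{3N}{2D} \right)^2+\frac{3N}{2} \cdot \frac{2N}{c} \leq \frac{651N^2}{c},$$
and the claim follows from Lemma \ref{lemma:G}(2).

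Since also $c \leq N^2$ and $\kappa+1 \leq 2N$, Theorem \ref{thm:conductor} and \eqref{eq:N} give
\[
\frac{\kappa+1}{\lC(f)} \leq (\kappa+1)(c+4N) \leq 660N^2 \leq 24000\,\chi(S)^2. \qedhere
\]
\end{proof}

\subsection{Necklaces}

Our examples come from a fibered cone with a surface of bounded complexity on its boundary, as in \cite{ALM16} and \cite{Yaz20}. We describe the fibers as quotients of an infinite cyclic cover, as in \cite{KS19}. To reach every genus with uniform constants, we run the construction in two versions, indexed by $e \in \{0,1\}$.

Fix $b \geq 1$. Glue a compact surface $A$ of genus $1$ to a compact surface $B$ of genus $b$, each with $e+1$ boundary circles, to obtain a closed surface $F$ of genus $b+1+e$.
\begin{itemize}
    \item If $e=1$, let $\eta$ and $\eta'$ be the two circles of $\partial A$, and let $P=\varnothing$.
    \item If $e=0$, let $P$ consist of two points of $\partial A$, dividing it into arcs $\eta$ and $\eta'$.
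\end{itemize}
In both cases, orient $\eta$ and $\eta'$ so that $\partial A=\eta'-\eta$.

\begin{lemma} \label{lemma:seed}
There is a homeomorphism $f_0$ of $F$, fixing $P$ pointwise and taking $\eta$ to $\eta'$ with their orientations, whose restriction to $F \setminus P$ is isotopic to a pseudo-Anosov map and has $\kappa \geq 2b-4$.
\end{lemma}
\begin{proof}
Enlarge $A$ to a subsurface of genus $1+e$ with one boundary circle. By the change of coordinates principle, some homeomorphism $h_0$ supported in this subsurface fixes $P$ and takes $\eta$ to $\eta'$. Let $\zeta=\eta$ if $e=1$, and let $\zeta$ be the boundary of a regular neighborhood of $\eta$ if $e=0$. Let $Y$ be the complementary component of $\zeta$ of positive genus. By Thurston's construction (\cite{Thu88}), some product $h$ of two Dehn twists in $Y$ is pseudo-Anosov on $Y$. We take $f_0=h_0h^j$ for a large $j$.

On $H_1(F;\R)$, the maps $h_0-1$ and $h^j-1$ have ranks at most $4$ and $2$. So $f_0$ fixes a subspace of dimension at least $2(b+1)-6$. The same bound holds on $F \setminus P$, whose homology surjects onto that of $F$.

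Every essential curve of $F \setminus P$ other than $\zeta$ meets $Y$ essentially. This applies to $f_0(\zeta)=h_0(\zeta)$ and to $f_0^{-1}(\zeta)=h^{-j}h_0^{-1}(\zeta)$. By \cite{MM99}, their projections to the arc and curve graph of $Y$ are far apart when $j$ is large. Distance in that graph is bounded in terms of intersection number. So for large $j$, each essential arc or curve in $Y$ has a total of at least $5$ intersections with these two curves.

Suppose that $f_0$ permutes a finite nonempty set of essential curves, which we realize as hyperbolic geodesics. Their total intersection numbers with $\zeta$, $f_0(\zeta)$, and $f_0^{-1}(\zeta)$ have a common value $I$. They meet $Y$ in $r \geq I/2$ essential arcs and curves, and $r \geq 1$ because $f_0$ does not preserve $\zeta$. But then $2I \geq 5r>2I$, which is absurd. Hence $f_0$ has no periodic curve, and is pseudo-Anosov.
\end{proof}

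\begin{prop} \label{prop:necklace}
Let $p,q \geq 2$ be coprime, let $b \geq 1$, and let $e \in \{0,1\}$. The closed surface of genus $p+qb+e$ admits a pseudo-Anosov map $f$ with
$$\kappa(f) \geq 2b-6 \qquad \text{and} \qquad \lC(f) \leq \frac{1}{q(p-1)}.$$
\end{prop}
\begin{proof}
Let $\widetilde{F}$ be the infinite cyclic cover of $F \setminus P$ dual to $\eta$. It is a chain of copies of $A \setminus P$ and $B \setminus P$, alternating from left to right. Let $\tau$ be the deck transformation that shifts two pieces to the right. Fix a copy $A_0$ of $A \setminus P$, with a lift of $\eta$ as its left boundary, and let $L$ be the union of the pieces to its left.

Since $\eta$ and $\eta'$ are homologous, $f_0$ has a lift $\alpha$ that commutes with $\tau$ and satisfies $\alpha(L)=L \cup A_0$. Set $\beta=\tau\alpha^{-1}$. Then $\beta(L)$ is the union of $L$ and a homeomorphic copy of $B \setminus P$. The maps $\alpha$ and $\beta$ generate a copy of $\Z^2$, and
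\begin{equation} \label{eq:monotone}
\alpha^i\beta^j(L) \subset \alpha^{i'}\beta^{j'}(L) \quad \text{whenever } i \leq i' \text{ and } j \leq j'.
\end{equation}

For any coprime $p,q \geq 1$, put $\sigma=\alpha^p\beta^q$. By \eqref{eq:monotone}, the sets $\sigma^m(L)$ are nested, exhaust $\widetilde{F}$, and have empty intersection. So $F_{p,q}=\widetilde{F}/\langle \sigma \rangle$ is a surface. It is a cyclic chain of $p$ copies of $A \setminus P$ and $q$ copies of $B \setminus P$, so it has genus $p+qb+e$ and $|P|$ punctures. Define $\phi_{p,q}(\alpha^i\beta^j)=qi-pj$. The kernel of $\phi_{p,q}$ is $\langle \sigma \rangle$, and the elements with $\phi_{p,q}=1$ all induce the same homeomorphism $f$ of $F_{p,q}$.

We check that $f$ is pseudo-Anosov. Let $M_0$ be the mapping torus of $f_0$ on $F \setminus P$. The lifts of the powers of $f_0$ to the universal cover form the group $\pi_1(M_0)$, which surjects onto $\langle \alpha,\beta \rangle$. Thus $\phi_{p,q}$ is a class on $M_0$, and its kernel in $\pi_1(M_0)$ is $\pi_1(F_{p,q})$. The peripheral subgroups of $\pi_1(F_{p,q})$ are its intersections with the cusp subgroups of $\pi_1(M_0)$, which are the stabilizers of the lifts of the points of $P$. By Stallings' fibration theorem (\cite{Sta62}) and the Dehn--Nielsen--Baer theorem, $M_0$ fibers with fiber $F_{p,q}$ and monodromy $f^{\pm 1}$. So $f$ is isotopic to a pseudo-Anosov map.

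Now let $p,q \geq 2$. When $e=0$ we have to fill in the two punctures, one on each cusp of $M_0$. Every rational class in the open quadrant spanned by $\phi_{1,0}$ and $\phi_{0,1}$ is fibered, and the faces of the Thurston norm ball are rational. So this quadrant lies in a single fibered cone, the one containing $\phi_{1,1}$. Let $\rho$ be a closed orbit on a boundary torus which is the suspension of an unstable prong. By Theorem \ref{thm:TF}, $\phi_{1,0}(\rho)$ and $\phi_{0,1}(\rho)$ are nonnegative integers with positive sum. Hence $\phi_{p,q}(\rho) \geq \min(p,q) \geq 2$. So each puncture of $F_{p,q}$ has at least two prongs, and $f$ extends to a pseudo-Anosov map of the closed surface.

In both cases, the mapping torus of $f$ on the closed surface is obtained from $M_0$ by at most two Dehn fillings. Since $\kappa+1$ is the first Betti number of the mapping torus, Lemma \ref{lemma:seed} gives $\kappa(f) \geq 2b-6$.

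Finally, take a nonseparating curve $\gamma$ in the interior of $A_0=\overline{\alpha(L) \setminus L}$. By \eqref{eq:monotone}, the curve $\alpha^{p-1}\sigma^m(\gamma)$ lies outside $\alpha(L)$ if $m \geq 0$, and inside $L$ if $m<0$. In either case it misses $\gamma$. Since $\alpha^{p-1}$ induces $f^{q(p-1)}$, the image of $\gamma$ in the closed surface is an essential curve that is disjoint from its image under $f^{q(p-1)}$. This bounds $\lC(f)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:homology}]
Let $b=k+3$. By \cite{BS20}, there is a constant $C_0$ such that $\LC(2g,g) \leq C_0/g$ for all $g \geq 2$. If $g<6b$, this gives $\LC(k,g) \leq 18C_0(k+1)/g^2$.

Suppose $g \geq 6b$. By Bertrand's postulate, there is a prime $q$ with $g/(6b) \leq q \leq g/(3b)$. It cannot divide both $g$ and $g-1$, so we can choose $e \in \{0,1\}$ with $q \nmid g-e$. Then $p=g-e-qb$ is coprime to $q$, and $p-1 \geq 2g/3-2 \geq g/2$. Proposition \ref{prop:necklace} gives a pseudo-Anosov map of $S_g$ with $\kappa(f) \geq 2k$ and $\lC(f) \leq 12b/g^2 \leq 36(k+1)/g^2$.
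\end{proof}

\section{Discussion and further questions} \label{sec:questions}

Theorem \ref{thm:sharp} does not give the exact value of $\LC(S_g)$, and we have made no attempt to estimate its constant $C$. It would be interesting to know the linear term of $1/\LC(S_g)$, and whether the minimum is attained by hyperelliptic maps, as it is asymptotically in \cite{KS19}. Lemma \ref{lemma:area} suggests starting from a list of the fibered cones for which the triangle $T$ has area exactly $\frac12$.

One can also let the number of punctures grow. Valdivia (\cite{Val14}) showed that $\LC(S_{g,n})$ has order $1/\chi^2$ along rays of positive rational slope in the $(g,n)$-plane. In view of the closed case, one might expect the same order everywhere between such a ray and the line $n=0$. Our methods show that this is false.

\begin{prop}
If $n \to \infty$ and $n/g \to 0$, then $\chi(S_{g,n})^2 \LC(S_{g,n}) \to \infty$.
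\end{prop}
\begin{proof}
Otherwise, by Theorem \ref{thm:conductor}, there are $\epsilon>0$ and a sequence of maps on such surfaces with $c \geq \epsilon N^2$. Once $n>C_3$, Proposition \ref{prop:class} provides a puncture $z$ with $\Psi(\mu_z)=0$. Then $\Psi$ sends the homology of the corresponding boundary torus onto $\Z y$, where $\pi(y)$ is the period of $z$. This torus contains a closed orbit, so $y \in \cK$.

Write $y=\sum_m r_m v(m)$ with $r_m \geq 0$. Since $|y| \geq 1$, we have $\sum r_m \geq 1/C_1$. Each $m \in \Sigma_0$ is at least $c/N \geq \epsilon N$ by Lemma \ref{lemma:coins}. Hence $n \geq \pi(y) \geq \epsilon N/C_1$, contradicting $n/g \to 0$.
\end{proof}

What is the order of $\LC(S_{g,n})$ in this intermediate range? An answer would seem to require a version of Lemma \ref{lemma:ranktwo} for conductors much smaller than $N^2$, where lattices of higher rank can appear.

Finally, Theorem \ref{thm:homology} leaves the constants undetermined. Does $g^2\LC(k,g)$ converge as $g \to \infty$ for each fixed $k$? By Theorem \ref{thm:sharp} it does for $k=0$.

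\end{document}
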